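\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[Rational smoothness via patterns of rank three]{Rational smoothness in arbitrary Coxeter groups\\ via patterns of rank three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Billey and Postnikov characterized the (rationally) smooth elements of finite Weyl groups by patterns in root subsystems of rank at most four. We give a pattern criterion valid in every Coxeter group. An element $w$ is rationally smooth if and only if its patterns of rank three are rationally smooth and the number of elements it covers equals the number of generators it involves. The second condition cannot be replaced by the smoothness of patterns of any bounded rank. The allowed patterns of rank three are listed explicitly. For Schubert varieties of arbitrary Kac--Moody groups, we deduce that smoothness differs from rational smoothness only in patterns of rank two. The proof is a study of collinear inversions. It uses no computer, even in types $E_8$, $F_4$ and $H_4$.
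\end{abstract}

\maketitle

\section{Introduction}

Let $(W,S)$ be a Coxeter system, with length function $\ell$ and Bruhat order $\le$. An element $w\in W$ is \emph{rationally smooth} if $P_w(t)=\sum_{x\le w}t^{\ell(x)}$ is palindromic. When $W$ is the Weyl group of a Kac--Moody group, this means that the Schubert variety $X_w$ is rationally smooth. We consider the following question: \emph{how can one see from the inversions of $w$ whether it is rationally smooth?}

For permutations, Lakshmibai and Sandhya \cite{LS} showed that one only has to look for the patterns $3412$ and $4231$. For all finite Weyl groups the answer is as follows.

\begin{theorem}[Billey--Postnikov \cite{BP}]\label{t:BP}
An element of a finite Weyl group is (rationally) smooth if and only if this holds for its patterns in all root subsystems of types $B_2$, $G_2$, $A_3$, $B_3$, $C_3$ and $D_4$.
\end{theorem}

The proof goes type by type, and the exceptional types are verified by computer. Billey and Braden \cite{BiBr} explained geometrically why the condition is necessary.

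Less is known for infinite groups. Billey and Crites \cite{BC} gave a criterion for affine permutations. Richmond and Slofstra \cite{RS1} described the rationally smooth elements when $W$ has no parabolic subgroup of type $(2,b,c)$ with $b,c\ge3$ and $b<\infty$. This excludes all irreducible finite and affine groups of rank at least three except $\widetilde A_2$. Gaetz and Gao \cite{GG1} showed that the Grassmannian parabolic decompositions available in finite type need not exist in general. In \cite{GG2} they reduced the Lookup Conjecture, which concerns degrees in the Bruhat graph, to reflection subgroups of rank three.

Our goal is a pattern criterion with no hypothesis on $W$. We state it in Section~\ref{s:main}. Section~\ref{s:criteria} contains the tests for rational smoothness that we use. Section~\ref{s:parabolic} describes parabolic decompositions in terms of inversion sets, and Section~\ref{s:three} treats the elements of rank three. The main theorems are proved in Section~\ref{s:proof}.

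\section{Root subsystems and the main results}\label{s:main}

Let $\Phi=\Phi_+\sqcup\Phi_-$ be the root system of the geometric representation $V$ of $W$. All roots have length one. The \emph{inversion set} of $w$ is $I(w)=\Phi_+\cap w\Phi_-$. We write $\supp w$ for the set of generators occurring in $w$. For $J\subseteq S$, we let $V_J$ be the span of the corresponding simple roots, and $w_J$ the longest element of $W_J$ if there is one.

A \emph{root subsystem} is a subset $\Delta\subseteq\Phi$ that contains, with any two roots, all roots in their span. Intersections of $\Phi$ with subspaces, as used in \cite{BP}, are examples. The reflections in $\Delta$ generate a Coxeter group $W_\Delta$ with positive roots $\Delta\cap\Phi_+$ \cite{Dy1}. The \emph{pattern} $f_\Delta(w)$ is the element of $W_\Delta$ with inversion set $I(w)\cap\Delta$. Its \emph{rank} is the size of its support.

As in \cite{RS1}, we call $w$ \emph{$2$-palindromic} if it covers exactly $|\supp w|$ elements in Bruhat order.

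\begin{theorem}\label{t:main}
Let $W$ be any Coxeter group. An element $w\in W$ is rationally smooth if and only if it is $2$-palindromic and all its patterns of rank three are rationally smooth.
\end{theorem}

Each pattern of rank three is determined by three inversions, so there are at most $\binom{\ell(w)}3$ of them. The rationally smooth ones are listed in Section~\ref{s:three}.

In the Kac--Moody case, the two simple roots of a subsystem of rank two define a generalized Cartan matrix. So each pattern of rank two has its own Schubert variety.

\begin{theorem}\label{t:KM}
For any complex Kac--Moody group, symmetrizable or not, $X_w$ is smooth if and only if $w$ satisfies the conditions of Theorem~\ref{t:main} and all its patterns of rank two are smooth.
\end{theorem}

\begin{remark}
Rank three is optimal, since all dihedral elements are rationally smooth. The count of covers is also needed. Take a simply-laced star with center $s_0$ and $k\ge2$ leaves, and let $w=s_0s_1\cdots s_ks_0$. This element covers $k+2$ elements, so it is not rationally smooth. Any $k+1$ of its $k+2$ inversions are linearly independent. Hence each pattern of rank at most $k$ is a product of distinct generators, and is rationally smooth. The case $k=3$ is the $D_4$ pattern of \cite{BP}.
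\end{remark}

\section{Criteria for rational smoothness}\label{s:criteria}

We recall two known results. For $x\le w$, let $\deg(x)$ be the number of $\alpha\in\Phi_+$ with $s_\alpha x\le w$.

\begin{theorem}[Carrell--Peterson \cite{Car}, with \cite{Dy3,EW}]\label{t:CP}
The element $w$ is rationally smooth if and only if $\deg(x)=\ell(w)$ for all $x\le w$.
\end{theorem}

\begin{theorem}[\cite{BP,RS1,RS2}]\label{t:glue}
Let $w=uv$ with $u\in W_J$ and $v$ minimal in $W_Jw$. Suppose that $H=J\cap\supp v$ consists of right descents of $u$. Then $P_w=P_uP_{w_Hv}/P_{w_H}$. In the Kac--Moody case, $X_w$ is smooth if $X_u$ and $X_{w_Hv}$ are smooth.
\end{theorem}

\subsection{Points and lines}
We call the elements of $I(w)$ \emph{points}. A \emph{line} is a set $I(w)\cap P$ with at least two points, where $P$ is a plane in $V$. Its \emph{order} is $|\Phi_+\cap P|$. A line is \emph{thick} if it has at least three points, and \emph{thin} otherwise. It is \emph{complete} if it equals $\Phi_+\cap P$. The positive roots of $P$ that are not points are its \emph{missing roots}.

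The points of a line are consecutive roots of $P$. Two of them are \emph{endpoints} and the others are \emph{interior}. The inner product $c$ of two consecutive points is the \emph{cosine} of the line. It equals $\cos(\pi/m)$ for order $m$, and is at least $1$ for infinite order. Three consecutive points satisfy
\begin{equation}\label{e:line}
\eta_-+\eta_+=2c\,\beta .
\end{equation}
All reduced words of $w$ list an incomplete line in the same order, so such a line has a \emph{first} and a \emph{last} point.

The planes through a root $\alpha$ partition the other positive roots. Writing $\ell_P$ for the length of the pattern in $P$, we get, for $x<s_\alpha x$,
\begin{equation}\label{e:length}
\ell(s_\alpha x)-\ell(x)-1=\sum_{P\ni\alpha}\bigl(\ell_P(s_\alpha x)-\ell_P(x)-1\bigr).
\end{equation}
So $w$ covers $s_\beta w$ exactly when the point $\beta$ is interior to no line. We call such a point a \emph{vertex}. If $\beta$ is interior to a line with endpoint $\eta$, then $s_\beta w<s_\eta w$, so $\eta$ has smaller \emph{depth} $\ell(w)-\ell(s_\eta w)$. By induction on depth, $I(w)$ lies in the cone spanned by the vertices. Since $I(w)$ spans $V_{\supp w}$, \emph{the element $w$ is $2$-palindromic if and only if its vertices are linearly independent}.

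\begin{lemma}\label{l:rank}
The smallest root subsystem $\Delta$ containing three linearly independent roots has exactly three simple roots.
\end{lemma}

\begin{proof}
Realize $W_\Delta$ on a space that has its simple roots as a basis. Planes of roots correspond to maximal dihedral reflection subgroups \cite{Dy2}, so they are unchanged. In the new space, the roots in the span of the three given ones form a subsystem. By minimality it is all of $\Delta$.
\end{proof}

If a set $X$ of points spans a space of dimension three and lies in such a subsystem $\Delta$, we write $\gen X=I(w)\cap\Delta$ and call this a \emph{triangle}. It is the inversion set of a pattern of rank three.

\subsection{Dihedral cosets}
The map $f_\Delta$ identifies each coset $W_\Delta x$ with $W_\Delta$ and preserves the directed Bruhat graph \cite{Dy2}. We order the coset by the Bruhat order of $W_\Delta$. Its elements below $w$ then form an order ideal, which we call the \emph{ideal of the coset}.

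For $x\le w$ put $A(x)=\{\alpha\in\Phi_+: x<s_\alpha x\le w\}$. Distinct roots $\alpha,\beta\in A(x)$ are \emph{linked} if $s_\alpha x$ and $s_\beta x$ have a common upper bound in the ideal of the coset given by $\spn(\alpha,\beta)$. We call $x$ \emph{bad} if some two roots of $A(x)$ are not linked.

Detecting singularities in dihedral cosets is an idea of Dyer \cite{Dy4}. Degrees are also compared plane by plane, in order to reduce to rank three, in \cite{GG2}.

\begin{lemma}\label{l:bad}
\begin{enumerate}
\item The element $w$ is rationally smooth if and only if no $x\le w$ is bad.
\item Every pattern of a rationally smooth element is rationally smooth.
\item Let $x$ be a maximal bad element and $\alpha\in A(x)$. There are a subsystem $\Delta$ of rank three and a maximal element $z\ge s_\alpha x$ of the ideal of $W_\Delta x$ such that $f_\Delta(z)$ is not rationally smooth.
\end{enumerate}
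\end{lemma}

\begin{proof}
A finite ideal of a dihedral group is either principal or has two maximal elements of the same length $k$. In the first case its Bruhat graph is regular. In the second, the maximal elements have degree $k$, while the elements of length $k-1$ have degree $k+1$ and are bad.

Suppose that no element strictly above $x$ is bad, and let $\alpha\in A(x)$. Summing over the planes through $\alpha$, we find that $\deg(x)-\deg(s_\alpha x)$ is the number of roots of $A(x)$ not linked to $\alpha$. By downward induction, $\deg(s_\alpha x)=\ell(w)$. With Theorem~\ref{t:CP} this gives (1). It also shows that the number of roots not linked to $\alpha$ does not depend on $\alpha$.

Suppose that no element of $[y,w]$ is bad. By Newman's diamond lemma, $y$ lies below a unique maximal element of the ideal of any coset. If $w$ is rationally smooth, the ideal of $W_\Delta w$ is therefore the interval below $f_\Delta(w)$. It has no bad elements, which proves (2).

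For (3), we first note that the graph of links on $A(x)$ is connected. By \eqref{e:length}, a root that does not give a cover of $x$ is linked to one that gives a lower element. The covers of $x$ are connected through intervals of length two, because $[x,w]$ is shellable \cite{BB}. Each such interval lies in a dihedral coset \cite{Dy2}.

The graph is regular and not complete. So there are $\beta,\beta'$ such that $\beta$ is linked to $\alpha$ and $\beta'$, but $\alpha$ and $\beta'$ are not linked. These roots are independent, since the plane of an unlinked pair contains no third root of $A(x)$. Let $\Delta$ be the subsystem they generate. Then $s_\alpha x$, $s_\beta x$ and $s_{\beta'}x$ lie below the same maximal element $z$, and $f_\Delta(x)$ is bad for $f_\Delta(z)$.
\end{proof}

Let $D$ and $D'$ be the left and right descent sets of $w$. A point is \emph{outer} if it lies in $V_D$ or in $wV_{D'}$.

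\begin{lemma}\label{l:outer}
Suppose that every line contains an outer point. Then every $x\le w$ lies in $W_D\,y\,W_{D'}$, where $y=w$ or $y=s_\beta w$ for a point $\beta$. If, moreover, all patterns of rank three are rationally smooth, then so is $w$.
\end{lemma}

\begin{proof}
The group $W_D\times W_{D'}$ acts on the Bruhat graph of $[e,w]$. It preserves the direction of edges between distinct double cosets. By downward induction it therefore suffices to treat $x=s_\alpha s_\beta w<s_\beta w<w$. Then $\spn(\alpha,\beta)$ contains two points, hence an outer point $\eta$. Multiplying $x$ by $s_\eta$ on the left, or by $w^{-1}s_\eta w$ on the right, gives a neighbor of $w$ in the same double coset as $x$.

Suppose that $x$ is a maximal bad element. It is maximal in its double coset, since it has larger degree than all elements above it. By the first part, $s_\alpha x\in W_DwW_{D'}$ for some $\alpha\in A(x)$. So the element $z$ of Lemma~\ref{l:bad}(3) lies in this double coset. Raise $z$ to $w$ by successive multiplications with descents of $w$. Each step leaves the current coset, since $z$ is maximal in its ideal. Hence each step carries that ideal isomorphically onto the ideal of another coset. Thus $w$ has a pattern of rank three that is not rationally smooth.
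\end{proof}

\section{Parabolic decomposition}\label{s:parabolic}

In this section $w$ is $2$-palindromic and $\supp w=S$, so the vertices form a basis of $V$. A \emph{face} is the set of points in the span of some vertices. It is an \emph{edge} if it has two vertices, and a \emph{facet} if it has all but one. A face is \emph{complete} if it contains all positive roots in its span.

\begin{lemma}\label{l:complete}
A face whose edges are all complete is complete.
\end{lemma}

\begin{proof}
The vertices of the face are the simple roots of a reflection subgroup \cite{Dy1}, say with root system $\Phi'$. All positive roots of $\Phi'$ are points, so $\Phi'$ is finite. A plane spanned by two of its roots is conjugate to the plane of an edge, so $\Phi'$ is a root subsystem. By induction on depth, the face equals $\Phi'_+$. The pattern in $\Phi\cap\spn\Phi'$ has full support, so its inversions generate this whole finite root system. Hence that system equals $\Phi'$.
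\end{proof}

If $w=uv$ with $u\in W_J$ and $v$ minimal in $W_Jw$, then $I(w)\cap V_J=I(u)$ is a face. We call it a \emph{left face}. Likewise, the sets $I(w)\cap wV_J$ are the \emph{right faces}. Both are inversion sets of $2$-palindromic patterns. Passing to $w^{-1}$ moves the points by the isometry $-w^{-1}$ and exchanges left and right.

Every proper left face lies in a left facet: starting from $J=\supp u$, repeatedly add the first letter of $v$ to $J$. The vertex outside a left facet comes from the last letter of $v$, so it is itself a right face.

Now fix a left facet $F$ and a right facet $F'\ne F$, and put $K=F\cap F'$. Let $\gamma$ be the vertex outside $F'$ and $\gamma'$ the vertex outside $F$. A root with positive $\gamma'$-coefficient is positive. A root with positive $\gamma$-coefficient is made negative by $w^{-1}$. Hence
\begin{equation}\label{e:middle}
\text{every root with positive coefficients on $\gamma$ and $\gamma'$ is a point.}
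\end{equation}

A \emph{level} consists of the points lying over one ray of $V/\spn K$. The levels are ordered from the first, $F\setminus K$, to the last, $F'\setminus K$. The others are the \emph{middle} levels. Geometrically, $F$ and $F'$ correspond to two vertices of the Coxeter complex, and the middle levels consist of the walls crossed successively by the segment between them (compare \cite{BH}). There is a reduced word of $w$ that lists the levels in order, with $K$ inserted between any two chosen consecutive levels.

\section{Elements of rank three}\label{s:three}

In rank three, $K$ is a single vertex $\rho$, and each level together with $\rho$ is a line. We call the number of points of this line the \emph{size} of the level, and its endpoint other than $\rho$ the \emph{lowest} point.

\begin{proposition}\label{p:three}
Let $w$ be rationally smooth of rank three, and suppose that $F,F'$ give at least three levels. Up to exchanging left and right, one of the following holds.
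\begin{enumerate}
\item[(a)] The sizes are $(2,\dots,2)$, and $\rho$ is orthogonal to all other points.
\item[(b)] The sizes are $(j,2,m)$ with $2\le j\le m$, and $F$, $F'$ have order $m\ge3$.
\item[(c)] The sizes are $(m,3,m')$ or $(3,\dots,3)$, and $F$, $F'$ are complete.
\item[(d)] The sizes are $(j,2,3,m)$ with $m\ge4$, $F$ has order $3$, and $F'$ is complete.
\item[(e)] The element $w$ is the longest element of type $B_3$ or $H_3$.
\end{enumerate}
\end{proposition}

\begin{proof}
A reducible group gives (a). If no two generators commute, write $w=uv$ with $I(u)=F$. Then $v$ has full support. By \cite[Section~3]{RS1}, $u$ is the longest element of $\gen{r,s}$ for a suitable labeling, and there are two possibilities for $v$. Either $v=tr\cdot sts\cdots$ has length $m_{st}+1$ and $m_{rt}=3$, or $W=\widetilde A_2$ and $v$ is a spiral word of even length. The same applies to $w^{-1}$, and this gives (c).

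So let the diagram be a path $r-s-t$. The group acts on the sphere, the Euclidean plane or the hyperbolic plane. The levels correspond to consecutive vertices on the wall of $\rho$.

\emph{Step 1: a middle level of size $k\ge4$ occurs only in case (e).}
Suppose first that $W$ is infinite, with labels $p\le q$. The lowest point $\beta$ of this level is not a vertex. So it has neighbors $\eta_\pm$ on a line crossing the levels. The walls of $\rho$, $s_\beta\rho$ and $\eta_-$ bound a triangle made of $N\ge2$ chambers. Its angles are $\pi-2\pi/k$ and two angles $\varphi_\pm\ge\pi/q$. Comparing angle defects gives
\[
N\pi\Bigl(\frac12-\frac1p-\frac1q\Bigr)=\frac{2\pi}k-\varphi_--\varphi_+ .
\]
Since $k\in\{p,q\}$, this forces $\varphi_\pm=\pi/q$, and either $W$ is affine or $k=4<q$. By \eqref{e:line}, both $(\eta_\pm,\rho)$ are negative. So $\eta_\pm$ are the lowest points of complete levels of size $q$. If these are middle levels, then $W$ is affine and we repeat the argument along the same line of parallel walls. It follows that all three edges are thick.

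Deleting a vertex of a thick edge gives an element covered by $w$. Its inversions in that plane still form a face of the cone of inversions, with two endpoints. So each edge gives two elements of length $\ell(w)-2$, six in all. But $W$ has only five elements of length two.

Now let $W$ be finite, with $m_{rs}=3$ and $m_{st}=k$, and write $w=w_Su$. As $w\ge rw_{\{s,t\}}r$, all reflections $z$ lie below $w$, except possibly those for which $w_Sz$ is one of
\[
rt\quad(k=4);\qquad rt,\ \ srts,\ \ tsrtst,\ \ rsrtsr,\ \ rtsrtsrt\quad(k=5).
\]
By Theorem~\ref{t:CP}, exactly $\ell(u)$ of these fail to lie above $u$. Comparing subwords leaves $u\in\{e,s,tst\}$. The last two have four covers each, so $w$ would not be $2$-palindromic. Hence $u=e$.

\emph{Step 2: the sizes $(j,2,j')$.}
Here $w=a\,tr\,a'$, where $a,a'$ are alternating words in $s,t$ of lengths $j-1$ and $j'-1$. Put $m=m_{st}$. Below $w$ there are $\min(m,j+j'-1)$ reflections of $\gen{s,t}$, and $\min(j,j')$ conjugates of $r$ under $\gen{s,t}$. The total exceeds $\ell(w)=j+j'$ unless $\max(j,j')=m$. This gives (b).

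\emph{Step 3: a middle level of size $3$.}
We may assume $m_{rs}=3$. Up to reversal, the orders of the levels form an initial part of $(m,3,2,3,m)$. Let $a$ be the alternating word in $s,t$ of length $j-1$ ending in $t$. Let $a'$ be the one of length $j'-1$ starting with $t$. The table counts reflections below $w$ of three kinds: those of $\gen{s,t}$, and the conjugates of $r$ and of $rstsr$ under $\gen{s,t}$.
\[
\begin{array}{l|l|c|c|c}
\text{sizes}&w&\gen{s,t}&r&rstsr\\ \hline
(j,3,2)&a\,srst&\min(m,j+1)&3&0\\
(j,3,2,2)&a\,srsts&\min(m,j+2)&\min(j,3)+1&0\\
(j,3,2,3)&a\,srstsr&\min(m,j+2)&\min(j,3)+1&1\\
(j,3,2,3,j')&a\,rstsrs\,a'&\min(m,j+j'+1)&\min(j+2,j',m-1)+1&j
\end{array}
\]
The second and third rows need $m\ge4$. The last needs $m\ge5$, and there we assume $j\le j'$. The total exceeds $\ell(w)$ in the last row always, and in the other rows when $j<m$. This leaves (c) and (d).
\end{proof}

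We now describe these configurations. The descriptions follow from the reduced words above, and \eqref{e:length} shows that no thick line has been omitted. Call a triangle \emph{split} if it is the union of two edges. This covers the case of two levels, case (a), and case (b) with $j=2$.

In cases (b) and (d), the second level is a single point $\sigma\perp\rho$, the \emph{apex}. The map $-s_\sigma$ takes the roots of $\spn F$ on the side of $\gamma$ onto the third level.

A \emph{pyramid} is a triangle of type (b) with $j\ge3$. Its thick lines are $F$, $F'$, and $j-1$ lines of three points with $\sigma$ in the middle. The one through the $i$-th point of $F$ after $\rho$ has cosine
\[
\kappa\,\frac{\sin(i\pi/m)}{\sin(\pi/m)},\qquad\text{where }\kappa=-(\alpha_r,\alpha_s)\ge\tfrac12 .
\]
So one of them is incomplete, unless $w$ is the longest element of type $A_3$.

In case (c), the thick lines are the levels of size at least three, the edge $\gamma\gamma'$ formed by the lowest points, and the image of this edge under $s_\rho$. By \eqref{e:line}, the last two have cosine $\cos(\pi/m)+\cos(\pi/m')$. If $m,m'\ge3$, they have infinite order, and we call the triangle an \emph{antiprism}.

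The elements with sizes $(2,3,m)$ and $(2,2,3,m)$ are the pyramids $(3,2,m)$ and $(4,2,m)$ with $\kappa=\frac12$, seen from another vertex.

A \emph{capped pyramid} has sizes $(3,2,3,m)$ with $m\ge5$. It consists of the pyramid $(4,2,m)$ and the extra point $\gamma$. Let $\tau$ be the lowest point of the third level. Besides three levels, it has four thick lines, all incomplete. These are the line $(s_\rho\gamma,\sigma,\tau,\gamma')$ of order $m$, a line of three points from $\gamma$ through $\tau$ to $F'$, and their images under $s_\rho$.

Thus \emph{a rationally smooth triangle is split, complete, a pyramid, a capped pyramid or an antiprism}. The converse also holds, though we do not need it. In a pyramid or capped pyramid the quotient of $[e,w]$ by the dihedral group of $F'$ is a chain, and antiprisms are treated in \cite{RS1}.

\begin{lemma}\label{l:facts}
Let $E$ be a rationally smooth triangle.
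\begin{enumerate}
\item If an interior point of a line lies on a second thick line, then every vertex lies on two thick lines.
\item A point $\sigma$ on no edge is interior to at least two lines. Suppose all these lines end on the two edges through a vertex $\rho$. Then these edges are thick, the third edge is thin, and $\sigma$ is interior to a line through each vertex of the third edge. Also, $E$ is complete, a pyramid or a capped pyramid.
\item Let $F$ be an incomplete left edge. Suppose that a point of $F$ other than the last lies on a second thick line, or that a missing root of $F$ lies in the plane of another line. Then $E$ is of type \textup{(b)} or \textup{(d)} with this $F$. Every missing root $\mu$ of $F$ then lies in the plane of a line through the apex.
\item If a point is interior to a line of infinite order and is an endpoint of a thick line, then the latter is complete of order three.
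\item If $E$ spans a finite root system, is not complete, and has at least four points, then among any three points two lie on a thick line.
\end{enumerate}
\end{lemma}

\begin{proof}
All of this is read off from the descriptions, except (2) for complete triangles. There let $m_{rs}=3$. The interior points of the line from $\alpha_t$ to $\alpha_r+\alpha_s$ are also interior to lines through $\alpha_r$, and they satisfy the conclusion. The number of other roots on no edge is $0$, $1$, $5$ in types $A_3$, $B_3$, $H_3$. Each has depth at least seven, so it is interior to two lines by \eqref{e:length}. Each is interior to a line joining $\alpha_s$ or $\alpha_t$ to a point on no edge.
\end{proof}

\section{Proof of the main theorems}\label{s:proof}

The conditions of Theorem~\ref{t:main} are necessary by Lemma~\ref{l:bad}(2). From now on we assume that $w$ satisfies them and that $\supp w=S$. They are inherited by left and right faces. We prove that $w$ is rationally smooth by induction on $n=|S|$, the case $n\le3$ being clear.

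\subsection{Two lemmas}

\begin{lemma}\label{l:separator}
Let $A$ be a left face, $A'$ a right face, and $Z=A\cap A'$. If $Z$ lies in the span of $A\setminus Z$ and in the span of $A'\setminus Z$, then $Z$ is complete.
\end{lemma}

\begin{proof}
Let $T$ be the set of points of $Z$ lying on a thick line of $A'$ that leaves $Z$. By induction on depth, $A'\setminus Z$ lies in the span of $T$ and the vertices outside $Z$. If a point of $T$ is interior to a line, Lemma~\ref{l:facts}(1) puts both endpoints in $T$. So $T$ lies in the span of the vertices it contains. By hypothesis, all vertices of $Z$ are then in $T$.

Suppose that $Z$ has an incomplete edge, with a missing root $\mu$. By Lemma~\ref{l:facts}(3), $\mu$ lies in the plane of a line in $A'\setminus Z$. Symmetrically, it lies in the plane of a line in $A\setminus Z$. These two lines are edges of the triangle they generate, so they share a vertex. But their planes meet in the span of $\mu$. Hence all edges of $Z$ are complete, and Lemma~\ref{l:complete} applies.
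\end{proof}

Fix two vertices $\gamma_1,\gamma_2$, and let $F_i$ be the facet not containing $\gamma_i$. A point $\sigma\notin F_1\cup F_2$ is \emph{primary} if every line having $\sigma$ as an interior point ends on $F_1$ and on $F_2$. We call these lines the \emph{chords} of $\sigma$. Any point of least depth outside $F_1\cup F_2$ is primary.

\begin{lemma}\label{l:core}
Let $\sigma$ be primary.
\begin{enumerate}
\item The endpoints in $F_i$ of two chords are collinear with a point of $F_1\cap F_2$.
\item Each of $\gamma_1,\gamma_2$ lies on a chord. Either $\sigma$ lies on the edge $\gamma_1\gamma_2$, or this edge is thin and $\gen{\gamma_1,\gamma_2,\sigma}$ is complete, a pyramid or a capped pyramid. In the latter case its third vertex lies in $F_1\cap F_2$ and on two thick edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Two chords generate a triangle that meets $F_1$ and $F_2$ in edges. These edges share a vertex, which gives (1).

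Among the endpoints $\eta\in F_2$ of chords, choose one that minimizes the sum of its coefficients divided by its $\gamma_1$-coefficient. If $\eta\ne\gamma_1$, then $\eta$ is interior to a line $L\subseteq F_2$. Apply Lemma~\ref{l:facts}(2) to $\gen{L,\sigma}$. It shows that one endpoint of $L$ is in $F_1$ and that the other lies on a chord. This contradicts the choice of $\eta$. So $\gamma_1$ lies on a chord, and so does $\gamma_2$. If these two chords differ, apply Lemma~\ref{l:facts}(2) to the triangle they generate.
\end{proof}

We call the triangle in (2) the \emph{core} of $\sigma$.

\subsection{The choice of facets}\label{ss:choice}
Suppose first that $w\in W_JW_{J'}$ for proper subsets $J,J'\subset S$, and choose them minimal. Write $w=uv$ as in Theorem~\ref{t:glue}. Then $\supp v=J'$, so the points outside $V_J$ span $wV_{J'}=uV_{J'}$. Symmetrically, the points outside $wV_{J'}$ span $V_J$. By Lemma~\ref{l:separator}, all positive roots in $uV_{J\cap J'}$ belong to $I(u)$. So $J\cap J'$ consists of right descents of $u$. The elements $u$ and $w_{J\cap J'}v$ correspond to proper left and right faces. Theorem~\ref{t:glue} and induction finish this case.

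Otherwise, choose a left facet $F$ and a right facet $F'$ so that the number of points outside $F\cup F'$ is as small as possible. This number is positive. Also $F\ne F'$, because the vertex outside $F$ lies in a right facet. We use the notation of Section~\ref{s:parabolic}, and assume $n\ge4$.

\begin{lemma}\label{l:span}
The first level spans $\spn F$, the last level spans $\spn F'$, and $K$ is complete.
\end{lemma}

\begin{proof}
Let $\spn F=V_J$ with $J=S\setminus\{s\}$. The first level is $I(a)$ for a prefix $a\in W_J$ of $w$. The element $as$ is also a prefix, and its last inversion is a middle point. Suppose that $t\in J\setminus\supp a$. A left facet containing $I(w)\cap V_{S\setminus\{t\}}$ then contains the first level and this middle point. This contradicts the choice of $F$. The second claim is symmetric, and the third follows from Lemma~\ref{l:separator}.
\end{proof}

So $K$ is the positive system of a finite reflection group $W_K$. A \emph{$K$-line} is a line with exactly one point in $K$. Unless we say otherwise, ``primary'' now refers to $\gamma,\gamma'$. If $C$ is a chord and $\rho\in K$, then Proposition~\ref{p:three} applies to $\gen{\rho,C}$ with the levels inherited from $w$.

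Let $\sigma$ be primary. By \eqref{e:middle}, its level together with $K$ is a finite positive system. Its simple roots are $\sigma$ and the vertices of $K$. Put
\[
R=\{\rho\in K:(\rho,\sigma)\ne0\},\qquad K^\sigma=K\cap\spn R .
\]
Thus $K^\sigma$ is the union of the components of $K$ attached to $\sigma$.

\begin{lemma}\label{l:level}
Suppose that $\sigma$ has an incomplete chord $C$.
\begin{enumerate}
\item The component of $\sigma$ in the root system of its level is simply-laced.
\item If $R=\emptyset$ and $C$ has three points, then $\sigma$ is the only middle point.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, then $\sigma$ lies on a $K$-line with at least four points. To see this, follow the diagram from $\sigma$ to the multiple bond; this reduces the claim to rank two, $B_3$ or $H_3$. That $K$-line and $C$ generate a triangle of type (e), which is impossible as $C$ is incomplete.

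In (2), the level of $\sigma$ is $\{\sigma\}$. The map $-s_\sigma$ preserves $\spn K$ and exchanges the rays of the first and last levels. By \eqref{e:middle}, it permutes the middle points. Another middle point $\tau$ would therefore lie, with $\sigma$ and $-s_\sigma\tau$, on a chord with at least five points. This chord and $C$ generate a triangle of type (b) or (d), where no such chord exists.
\end{proof}

\subsection{The case where $F$ is incomplete}
The case where $F'$ is incomplete is symmetric. Fix a primary point $\sigma$. Let $O$ be the set of points of $F$ that lie on chords with three points.

\smallskip\noindent\emph{Step 1. If an incomplete $K$-line $L$ meets $O$, then $\gen{L,\sigma}$ is of type \textup{(b)} with apex $\sigma$.}

By Lemma~\ref{l:facts}(3) it is of type (b) or (d). In type (d) with $j=2$, a chord of a primary point has four points, so this type is excluded.

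In particular, $L$ has finite order, its point in $K$ is orthogonal to $\sigma$, and its other points lie in $O$. Moreover, $\pm s_\sigma\mu\in F'$ for each missing root $\mu$ of $L$.

\smallskip\noindent\emph{Step 2. We have $\gamma\in O$, and some thick incomplete $K$-line $L_0$ meets $O$.}

By Lemma~\ref{l:complete}, $F$ has an incomplete edge $\gamma\rho$ with $\rho\in K$. Let $C$ be the chord through $\gamma$. If $\gamma$ lies on a thick incomplete $K$-line $L_0$, then $\gen{L_0,C}$ is of type (b) by Lemma~\ref{l:facts}(3), and we are done.

Otherwise the edge $\gamma\rho$ is thin. By Lemma~\ref{l:span}, some point of $F$ involves both $\gamma$ and $\rho$. So Lemma~\ref{l:core}, applied inside $F$, gives a core $E$ with vertices $\gamma,\rho,\rho'$, where $\rho'\in K$. Since $\gamma$ is on no thick incomplete $K$-line, $E$ is a pyramid $(m,2,m)$ with $m\ge4$ and $\kappa=\frac12$. In this pyramid the missing root $\mu=\pm s_\rho\gamma$ of the edge $\gamma\rho$ is also a missing root of a thick line $L_0$ through the apex. (With the generators of Section~\ref{s:three}, this is the identity $sts\alpha_r=\alpha_r+2\cos(\pi/m)\,s\alpha_t$.)

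Let $\sigma'$ be the point of $C$ next to $\gamma$. It is the apex of $\gen{\rho,C}$, so $\mu$ lies in the plane of a line starting at $\sigma'$. By Lemma~\ref{l:facts}(3), $\gen{L_0,\sigma'}$ is of type (b) with apex $\sigma'$. Hence $\sigma'$ is orthogonal to two points of the line $\rho\rho'$, and so to $\rho'$.

Suppose that $C$ has four points. Then $-s_{\sigma'}$ takes the first level of $\gen{\rho',C}$ to a middle level of size $m$. So this triangle is complete of type $B_3$, with sizes $(4,2,4,2)$. There, no line of four points crosses the levels starting from $\gamma$. Therefore $C$ has three points and $\sigma'=\sigma$, which proves Step 2.

The pyramid $\gen{L_0,\sigma}$ contains an incomplete chord with three points. So Lemma~\ref{l:level} applies.

\smallskip\noindent\emph{Step 3. We have $R=\emptyset$.}

We first claim that a thick incomplete $K$-line $L$ meeting $O$ is orthogonal to each $\rho\in R$. By Step 1, the lines from $\rho$ to the points of $L\setminus K$ are complete. If they are all thin, the claim holds.

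Otherwise consider $E=\gen{L,\rho}\subseteq F$. Its right edge $E\cap K$ is complete, and has order at most three by Lemma~\ref{l:level}(1). There are at least two other thick lines, and $L$ is incomplete of finite order. So the sizes of $E$, ending with $E\cap K$, are $(3,2,3)$, $(m,3,2)$ or $(m,3,2,3)$.

In the first case, two incomplete $K$-lines pass through the apex of $E$, which lies on $L$. Step 1 then gives $\rho\perp\sigma$, a contradiction.

In the other cases, $L$ is the incomplete edge of the pyramid $(m,2,3)$ or $(m,2,4)$ contained in $E$, or its mirror image. (In a capped pyramid we may first have to replace $L$ by the line of four points through its interior point.) So a missing root $\mu$ of $L$ lies in the plane of a line $L^*\subset F\setminus K$, through the apex of that pyramid or its mirror image. Now $L^*$ is an edge of $\gen{L^*,\sigma}$. The face $\gen{L^*,\sigma}\cap F'$ contains $\pm s_\sigma\mu$ and is disjoint from $L^*$, so it is the opposite vertex. The plane through this vertex and $\mu$ contains no other point of the triangle. But it contains $\sigma$. This proves the claim.

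It follows that $\gamma\perp K^\sigma$. Indeed, by Step 2, either $\gamma\in L_0$, or $\gamma$ lies in the span of $L_0$ and a plane of $K$ of order at least four. Such a plane is orthogonal to $K^\sigma$ by Lemma~\ref{l:level}(1).

Suppose that $R\neq\emptyset$, and take a vertex $\rho\in R$. The edge $\gamma\rho$ is complete by Step 1, hence thin. Lemma~\ref{l:core}, applied inside $F$, gives a triangle with thick edges $\gamma\rho'$ and $\rho\rho'$, where $\rho'\in K$. Then $\rho'\in K^\sigma$. The line $\gamma\rho'$ is thick and has orthogonal endpoints, so it is incomplete. By the claim it is orthogonal to $K^\sigma$, which is absurd.

\smallskip
By Lemma~\ref{l:level}(2), $\sigma$ is the only middle point. Put $A=F\setminus K$ and $B=-s_\sigma(F'\setminus K)$. These are sets of roots in $\spn F$ on the same side of $\spn K$, and $A\cap B=O$. By Proposition~\ref{p:three},
\begin{equation}\label{e:AB}
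\begin{gathered}
\text{if a plane through a point of $K$ meets both $A$ and $B$,}\\
\text{then one of them contains all its roots on that side.}
\end{gathered}
\end{equation}

\noindent\emph{Step 4. The facet $F'$ is complete.}

Suppose not. By symmetry, $B$ has a thick incomplete $K$-line $L_0'$ whose points outside $K$ lie in $O$. By \eqref{e:AB}, its plane is not that of $L_0$. Take $\eta'\in L_0'\cap O$ outside the plane of $L_0$, and let $\Delta$ be the subsystem generated by $L_0$ and $\eta'$. Any two points of $O$ lie on a $K$-line, by Lemma~\ref{l:core}(1). So $Q=\Delta\cap K$ has rank two, and $A$ and $B$ give two triangles in $\Delta$ with edge $Q$, neither of them split. The first is incomplete. It is not an antiprism, since $L_0$ has finite order. So the diagram of $\Delta$ is a path.

We show that the second triangle is complete. The last point $\theta$ of $A\cap\Delta$ has the property that $-\theta$ extends the simple roots of $Q$ to a simple system of $\Delta$. Its image $\theta^*$ under the longest element of $W_Q$ lies in $B$. A triangle containing both $\theta$ and $\theta^*$ is complete. Suppose that both triangles are incomplete. If $-\theta$ is an end node, then $\theta$ and $\theta^*$ differ by a reflection of $W_Q$, contradicting \eqref{e:AB}. If it is the middle node, both triangles have sizes $(m,3,2)$. Their thick incomplete lines then span the same two planes, again contradicting \eqref{e:AB}.

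Hence $A\cap\Delta\subseteq O$, and any two of its points lie on a $K$-line. Symmetrically, $A$ gives a complete triangle in the subsystem generated by $L_0'$ and any $\eta\in L_0\cap O$ outside its plane. So $L_0$ and $L_0'$ have no common point in $O$, and every line $\eta\eta'$ of $F$ with $\eta\in L_0\cap O$ and $\eta'\in L_0'\cap O$ is complete.

Among pyramids and capped pyramids, this happens only in a pyramid $(m,2,m)$ with $m\ge4$, with $L_0$ passing through the apex. Thus $L_0\cap O$ consists of an interior point $\xi$ and an endpoint $\varepsilon$. The lines from $\xi$ to $L_0'\cap O$ have order three, and those from $\varepsilon$ have order at least four. The same holds for the points $\xi',\varepsilon'$ of $L_0'$. The line $\xi\varepsilon'$ gives a contradiction.

\smallskip
Now $A=O$. So any two points outside $F'$ are collinear with a point of $F'$. All points of $F'$ are outer, and $w$ is rationally smooth by Lemma~\ref{l:outer}.

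\subsection{The case where $F$ and $F'$ are complete}
By Lemma~\ref{l:span}, $F$ and $F'$ are irreducible finite positive systems of rank at least three. So their lines have order at most five, and both $\gamma$ and $\gamma'$ are attached to every component of $K$. The set $I(w)\setminus K$ is $W_K$-invariant. Let $\theta$ and $\theta'$ be the images of $\gamma$ and $\gamma'$ under the longest element of $W_K$.

If the edge $\gamma\gamma'$ is complete, then $w$ is a longest element by Lemma~\ref{l:complete}. So assume it is incomplete. In Steps 1--3 we also assume that no triangle $\gen{\rho,C}$, with $\rho\in K$ and $C$ a chord of a primary point, is a capped pyramid.

Fix a primary point $\sigma$. Either it lies on the edge $\gamma\gamma'$, or its core is an incomplete pyramid $(m,2,m)$. In both cases it has an incomplete chord $C$. Let $c>\frac12$ be the cosine of such a chord, and let $\eta_\pm$ be the neighbors of $\sigma$ on it. For $\rho\in R$, the triangle $\gen{\rho,C}$ is of type (c). Therefore
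\begin{equation}\label{e:cos}
(\eta_\pm,\rho)=-\cos\frac\pi{m_\pm},\qquad c=\cos\frac\pi{m_-}+\cos\frac\pi{m_+},\qquad 2\le m_\pm\le5 .
\end{equation}

\noindent\emph{Step 1. The level of $\sigma$ is $\{\sigma\}\cup(\sigma+R)$, and any two of its points lie on a $K$-line.}

By Lemma~\ref{l:level}(1), the claim says that $\sigma$ is an end node of a component of type $A$. If not, $R$ contains orthogonal roots $\rho,\rho'$. Let $m_\pm$ and $m_\pm'$ be the corresponding numbers in \eqref{e:cos}. The value of $c$ determines the unordered pair $\{m_-,m_+\}$. Since levels are finite, $m_-$ and $m_-'$ are not both larger than three, and neither are $m_+$ and $m_+'$. So $m'_\pm=m_\mp$, and we may assume $m_+\le3\le m_-$.

Put $\beta=\sigma+\rho$ and $\beta'=\sigma+\rho'$. Let $\xi=\eta_-$ if $m_+=3$, and $\xi=2c\eta_-+\rho$ if $m_+=2$. The line $\beta\beta'$ is thin, since these roots are orthogonal in a simply-laced system. The lines $\xi\beta$ and $\xi\beta'$ are thin by the description of type (c). We compute
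\[
(\xi,\beta)=\tfrac12,\qquad \tfrac12\le(\xi,\beta')\le\cos\tfrac\pi5 .
\]
So $\gen{\xi,\beta,\beta'}$ is incomplete and spans a finite root system. It contains the fourth point $-s_\beta s_{\beta'}\xi$. Indeed, this root equals $s_\rho s_{\rho'}\eta_+$ if $m_+=3$, and $2c\eta_++(4c^2-1)\rho'$ if $m_+=2$. This contradicts Lemma~\ref{l:facts}(5).

\smallskip\noindent\emph{Step 2. Either $w$ is rationally smooth, or the chords through $\gamma,\gamma'$ are incomplete and some chord has infinite order.}

Suppose that $C$ is the edge $\gamma\gamma'$. Then each $\gen{\rho,C}$ is of type (a) or (c). So every root of $K$ orthogonal to $\sigma$ is orthogonal to $\gamma$ and $\gamma'$. Hence $K=K^\sigma$, and $\gamma,\gamma'$ are attached to the same node as $\sigma$. This gives $m_\pm\ge3$ and $c\ge1$.

Suppose now that the core is a pyramid $(m,2,m)$, with third vertex $\rho_0\perp\sigma$. If $R=\emptyset$, then $\sigma$ is the only middle point by Lemma~\ref{l:level}(2). Every point of $F\setminus K$ then lies on a chord, and Lemmas~\ref{l:core}(1) and~\ref{l:outer} show that $w$ is rationally smooth.

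So let $R\ne\emptyset$. Take for $C$ the chord through $\gamma$ if $\kappa>\frac12$. Otherwise take the next chord of the core, which has $c=\cos(\pi/m)$. If $c\ge1$ we are done. If $c<1$, then by \eqref{e:cos} each $\rho\in R$ is orthogonal to exactly one of $\eta_\pm$. This divides $R$ into two classes.

Suppose that $\rho_0\notin K^\sigma$. Both classes occur, because $\gamma$ and $\gamma'$ are attached to $K^\sigma$. Take $\rho,\rho'$ in different classes. The reflection in $\rho-\rho'$ fixes $\sigma$ and moves $\eta_-$ to the endpoint of another chord. This endpoint lies on no $K$-line with the other points of $F\setminus K$ in the core, which contradicts Lemma~\ref{l:core}(1).

So $\rho_0=\rho-\rho'$ with $\rho,\rho'\in R$. If these were in the same class, one of $\eta_\pm$ would be orthogonal to both, while lying on a thick line with $\rho_0$. But no root of $A_3$, $B_3$ or $H_3$ is orthogonal to a subsystem of type $A_2$. Hence $|(\eta_-,\rho_0)|=c\ge\cos(\pi/4)$. It follows that $m\ge4$ and $\eta_-=\gamma$. The next chord has cosine $2c\cos(\pi/m)\ge1$.

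\smallskip\noindent\emph{Step 3. There are no other levels.}

If the edge $\gamma\gamma'$ is thick, let $M$ be the union of the levels of its interior points. These points are all primary, so the steps above apply to each. If the edge is thin, let $M$ be the level of $\sigma$. We show that all middle points lie in $M$.

First, $(\eta,\sigma)\ge0$ for all $\eta\in(F\cup F'\cup M)\setminus K$. By \eqref{e:cos}, $\gamma$ has nonnegative inner product with the whole level of $\sigma$. So $(\theta,\sigma)\ge0$. Each point of $F\setminus K$ is a positive multiple of $\theta$ minus a nonnegative combination of $K$, which gives the claim for $F$. The same works for $F'$. For $M$ it follows from Step 1 and the description of type (c).

Suppose that $\tau\notin M$ is a middle point of least depth. It is not primary. Indeed, if the edge is thick, all primary points lie on it. If the edge is thin, every primary point is the apex of a pyramid $(m,2,m)$. It then has equal coefficients on $\gamma$ and $\gamma'$, and so lies in the level of $\sigma$.

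So $\tau$ is interior to a line with one endpoint in $M$, and the other, $\eta$, in $(F\cup F'\cup M)\setminus K$. Applying $W_K$, we may assume that the first endpoint is $\sigma$. By Step 2 and Lemma~\ref{l:facts}(4), $(\eta,\sigma)=-\frac12$. This is a contradiction.

\smallskip
If $M$ is a single level, then Step 1 and Lemma~\ref{l:outer} show that $w$ is rationally smooth. Otherwise the edge has at least four points, and the triangles $\gen{\rho,C}$ with $\rho\in R$ have sizes $(3,\dots,3)$. Let $\sigma$ be the neighbor of $\gamma$ on the edge. The vertices of $K$, together with $-\theta$ and $\sigma$, are the simple roots at the chamber reached after the first level. They form the diagram $\widetilde A_{n-1}$. So $w$ is the longest element of a maximal parabolic subgroup, followed by a word that runs around the cycle and has length divisible by $n-1$. These are the twisted spiral elements, which are rationally smooth by \cite{BC}.

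\smallskip\noindent\emph{Step 4. Capped pyramids.}

Finally, suppose that some $\gen{\rho,C}$ is a capped pyramid, necessarily with $m=5$. Up to exchanging left and right, a primary point then has a chord $C=(\eta,\sigma,\tau,\eta')$ of order five, with $\rho\perp\sigma$ and $(\rho,\tau)=\pm\frac12$. For each $\rho'\in K$, the triangle $\gen{\rho',C}$ is of type (a) or is a capped pyramid. So $\rho'$ is orthogonal to one of $\sigma,\tau$, and has inner product $0$ or $\pm\frac12$ with the other.

Suppose that $(\rho',\sigma)\ne0$ for some $\rho'$. Then $\spn(\rho,\rho')$ contains no further positive roots. The situation is now symmetric, so we may assume that the primary point is $\sigma$. It has the chord $s_\rho C$, and a chord other than $C$ in $\gen{\rho',C}$. These two contradict Lemma~\ref{l:core}(1). Hence $\sigma\perp K$.

By Lemma~\ref{l:core}, $\gamma$ and $\gamma'$ are vertices of capped pyramids containing $C$. So they are $W_K$-conjugate to $\eta$ and $\eta'$. We may assume that $\gamma'=\eta'=2\cos(\pi/5)\tau-\sigma$. Then all bonds at $\gamma'$ in the diagram of $F'$ have label five. Thus $F'$ has type $H_3$ or $H_4$, and $K$ has type $A_2$ or $A_3$. Also $(\tau,\theta')=0$. So $\tau$, the vertices of $K$, and $-\theta'$ form a path with labels $3,\dots,3,5$.

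Let $\alpha$ be the simple root of the last middle level. It forms a simple system of $\Phi$, up to sign, with $-\theta'$ and the vertices of $K$. We claim that $\alpha=\tau$. For $n=4$ the form is positive definite, so $W=H_4$ and the claim is clear. For $n=5$, let a bar denote orthogonal projection to $\spn F'$. Then
\[
0>1-|\bar\tau|^2=x^2(1-|\bar\alpha|^2),
\]
where $x\ge1$ is the coefficient of $\alpha$ in $\tau$. Now $-\bar\tau$ is half of the shortest fundamental weight of $H_4$. On the other hand, $-\bar\alpha$ is a sum of fundamental weights with coefficients at least $\frac12$. Hence $x=1$ and $\bar\alpha=\bar\tau$.

So the diagram of $W$ is this path, with generators $s_1,\dots,s_n$ in order. Reading off the levels, we get $w=vw_J$ with $v=s_1s_2\cdots s_n\cdots s_2s_1$ and $J=S\setminus\{s_1\}$. The minimal coset representatives below $v$ are its suffixes. They form a chain, so $P_w$ is palindromic. This completes the proof of Theorem~\ref{t:main}.\qed

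\subsection{Proof of Theorem~\ref{t:KM}}
We may assume that $w$ is rationally smooth. The equivariant multiplicity of $X_w$ at $y\le w$ is then $\pm d_y\prod\alpha^{-1}$, where $\alpha$ runs over the positive real roots with $s_\alpha y\le w$. Here $d_y$ is a positive integer, and $y$ is a smooth point exactly when $d_y=1$ \cite{Kum,JW}.

Let $y=s_\beta w$. The multiplicities at $y$ and $w$ have opposite residues along $\beta$. This follows by induction from the nil Hecke recursion, as in \cite[Section~3]{GG2}. So $d_y$ is, up to sign, the ratio modulo $\beta$ of the two products of roots. Group the roots by the planes $P$ through $\beta$. All dihedral ideals are principal by Lemma~\ref{l:bad}, so
\[
d_y=\prod_{P\ni\beta}d_y^P ,
\]
where $d_y^P$ is the same invariant for the pattern of $w$ in $P$.

If $X_w$ is smooth, each pattern of rank two is therefore smooth at all neighbors of its top element. These include the identity or a descent, so the pattern is smooth.

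Conversely, suppose that all patterns of rank two are smooth. Then $X_w$ is smooth at every $s_\beta w$. We use induction on $n\ge3$. If $w\in W_JW_{J'}$ with $J,J'$ proper, we apply Section~\ref{ss:choice} and Theorem~\ref{t:glue}. Otherwise, since the label five does not occur, Section~\ref{s:three} and the proof above leave two cases.

In the first, the hypothesis of Lemma~\ref{l:outer} holds. Smoothness is constant on the double cosets of $W_D$ and $W_{D'}$, so $X_w$ is smooth. In the second, $w$ is a twisted spiral element. Its edge $\gamma\gamma'$ is a pattern of length at least three for the Cartan matrix of $\widetilde A_1$. This pattern is singular, so the case does not arise.\qed

\begin{remark}
For finite Weyl groups, Theorem~\ref{t:BP} shows that the count of covers in Theorem~\ref{t:main} can be traded for one pattern of type $D_4$. We have not reproved this. Nor have we classified, in general, the minimal patterns that fail to be $2$-palindromic.
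\end{remark}

\end{document}
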